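\documentclass[11pt,reqno]{amsproc}

\title[]{Finite Time Blow Up of Classical Solutions of an Oldroyd-B System with Nonnegative Stress}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\pa}{\partial}
\newcommand{\la}{\label}
\newcommand{\fr}{\frac}
\newcommand{\na}{\nabla}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\D}{{\mathcal D}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Cy}{{\mathcal C}}
\renewcommand{\div}{{\mbox{div}\,}}
\begin{document}
\begin{abstract}
We prove finite time blow up in $\Rr^3$ for the unforced Oldroyd-B model at zero Reynolds number and infinite Weissenberg number. The initial stress is nonnegative, has finite energy, is smooth except at one point, and belongs to $C^{1+\alpha}$, where $\alpha<\fr13$ is arbitrary.
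\end{abstract}

\maketitle
\section{Introduction}
The slow motion of a dilute polymer solution is described by a velocity $u$ and an added stress $\sigma$. The velocity solves the Stokes system
\be
-\Delta u + \na p = \div \sigma, \quad \div u = 0,
\la{stokes}
\ee
and in the Oldroyd-B model the stress obeys
\be
D_t \sigma = (\na u)\sigma + \sigma (\na u)^T - \sigma + (\na u) + (\na u)^T, \qquad D_t=\pa_t+u\cdot\na .
\la{full}
\ee
When the stress is large, the last three terms are of lower order. Without them we have the model at infinite Weissenberg number,
\be
D_t \sigma = (\na u)\sigma + \sigma (\na u)^T .
\la{sigeq}
\ee
In (\ref{sigeq}) the matrix $\sigma$ is a second moment of the distribution of polymers, so the stresses of physical interest are the nonnegative ones. For them the balance
\be
\fr{d}{dt}\int {\rm Tr}\,\sigma\, dx + 2\int|\na u|^2dx=0
\la{energy}
\ee
expresses the decay of a coercive energy.

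These equations have unique local solutions with $\sigma$ in $C^{\alpha}\cap L^p$ (\cite{csun}, \cite{c}), and solutions continue as long as $\int\|\sigma\|_{L^\infty}dt$ is finite (\cite{kmt}). The question whether they become singular in finite time is raised in (\cite{c}). The right-hand side of (\ref{sigeq}) is quadratic in $\sigma$, but (\ref{energy}) shows that on average it has the stabilizing sign: a stretched polymer pulls back on the flow that stretches it. Numerical evidence of unbounded growth in infinite time at a stagnation point is given in (\cite{ts}). Blow up is known for a one dimensional model without decay of free energy (\cite{csun}), and for explicit solutions with separated variables of the planar system with inertia (\cite{zgh}).

We prove here that nonnegative, finite energy, classical solutions of (\ref{stokes}), (\ref{sigeq}) in $\Rr^3$ do blow up. The stress is in $C^{1+\alpha}$ and the velocity in $C^{2+\alpha}$, for any given $\alpha<\fr13$. In particular, blow up takes place in each of the spaces $C^\alpha\cap L^p$, $0<\alpha<1$, of the local theory. Our initial stress has rank at most one, vanishes on a plane, and is not $C^2$ at the origin. We do not decide the case of $C^\infty$ data. For (\ref{full}) with smooth data and positive conformation tensor ${\mathbb I}+\sigma$ we obtain only arbitrarily large amplification.

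The construction starts from two facts about the stress
\[
|z/r|^{\fr43}\,e_z\otimes e_z ,
\]
written in cylindrical coordinates. It is a steady solution of (\ref{sigeq}) in the extensional flow $\nu(t)(-re_r+2ze_z)$, whatever the rate $\nu(t)$. Also, each of its dyadic shells produces, through (\ref{stokes}), a flow of this kind at the origin with a positive rate. We lower the exponent to $\fr43-\e$ and modulate the amplitude slowly in $\log r$. About $1/\e$ shells then act together, and their total strength obeys a Riccati inequality. The main difficulty is at the axis. There the profile is unbounded, and it drives a shear of size $r^{-1/3}$, so that estimates in terms of $\|\na u\|_{L^\infty}$ or $\|\sigma\|_{L^\infty}$ are of no use. We use instead a localized version of (\ref{energy}) for high derivatives, together with a Rellich identity which shows that lines under high tension are hard to bend.

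The approximation of the velocity by a hyperbolic flow whose rate is a sum over many scales is due to Kiselev and \v{S}ver\'ak (\cite{ks}) and to Elgindi (\cite{e}), who used it to prove blow up for the Euler equations with $C^{1+\alpha}$ velocity and small $\alpha$. Euler singularities from data which are smooth except at a point were constructed in (\cite{cmz}). The whole range $\alpha<\fr13$ for Euler flows without swirl was reached by Shkoller (\cite{sh}), by Chen, and by Shao, Wei, Zhang and Zhang (\cite{swzz}); see (\cite{bc}) for a further result and for references. There, as here, the exponent comes from comparing stretching with the change of aspect ratio in an axisymmetric strain. We also use the good unknown of Alinhac (\cite{al}).

The plan of the paper is the following. The second section contains the statement of Theorem \ref{main}, the Lagrangian description and the initial data. The third section is about the Stokes operator. In the fourth section we set up a continuity argument and bound the paths, and in the fifth we bound high derivatives of the stress. The sixth section concludes the proof.

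\section{Stokes flow coupled with an aligned stress}
We work in $\Rr^3$, with velocities that vanish at infinity.
\begin{thm}\la{main}
Let $0<\alpha<\fr13$. There exists a symmetric, nonnegative
\[
\sigma_0\in C^{1+\alpha}(\Rr^3)\cap L^1(\Rr^3)\cap C^{\infty}(\Rr^3\setminus\{0\})
\]
such that the solution of (\ref{stokes}), (\ref{sigeq}) with initial datum $\sigma_0$ has a finite maximal time of existence $T$. The solution is nonnegative, belongs to $L^\infty(0,t;C^{1+\alpha}\cap L^1)$ for all $t<T$, and obeys
\[
\int_0^T\|\sigma(t)\|_{L^\infty}dt=\infty,\qquad \fr{C_0^{-1}}{T-t}\le \pa_3u_3(0,t)\le \fr{C_0}{T-t}
\]
for some constant $C_0$. On compact subsets of $\Rr^3\setminus\{0\}$ the stress stays bounded up to time $T$.
\end{thm}
\begin{rem}\la{damp}
If $\sigma$ solves (\ref{stokes}), (\ref{sigeq}), then $\Gamma e^{-kt}\sigma(x,\Gamma(1-e^{-kt})/k)$ solves the same system with $-k\sigma$ added to the right-hand side of (\ref{sigeq}). Taking $\Gamma>kT$, we see that linear damping does not prevent blow up.
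\end{rem}
\begin{cor}\la{infl}
Let $0<\alpha<\fr13$. There exists $C_0$ such that for every $N$ there are $\Gamma>0$ and a nonnegative $\sigma_0\in C_0^\infty(\Rr^3)$, with $\|\sigma_0\|_{C^{1+\alpha}}+\|\sigma_0\|_{L^1}\le C_0\Gamma$, for which the smooth solution of (\ref{stokes}), (\ref{full}) obeys $\|\sigma(t)\|_{L^\infty}\ge N\Gamma$ at some time $t\le 2/\Gamma$.
\end{cor}

We write $x=(x_h,z)$ and $r=|x_h|$. All fields are axisymmetric, without swirl, and symmetric under reflection in the plane $z=0$, which we call simply the plane. For $z>0$ we put
\[
\xi=\log r,\quad \zeta=\log z,\quad h=\zeta-\xi,\quad y=\log|x|,\quad \phi=\fr{r}{|x|},\quad \psi=\fr{z}{|x|},
\]
\[
Z=(Z_1,Z_2)=(r\pa_r,z\pa_z),\qquad w=(w_1,w_2)=\left(\fr{u_r}{r},\fr{u_z}{z}\right),
\]
and $Z^n=Z_1^{n_1}Z_2^{n_2}$. Thus $D_t=\pa_t+w\cdot Z$. Incompressibility reads $(Z_1+2)w_1+(Z_2+1)w_2=0$, and
\be
w_1=-\int_0^1((Z_2+1)w_2)(\theta r,z)\,\theta\, d\theta,\qquad w_2=\int_0^1(\pa_zu_z)(r,\theta z)\,d\theta .
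\la{avg}
\ee
If ${\mathbb K}$ is a Fourier multiplier whose symbol is homogeneous and smooth away from the origin, then so is $[x_i\pa_j,{\mathbb K}]$, with the same degree. Consequently
\be
Z^n{\mathbb K}=\sum_{m\le n}{\mathbb K}_{nm}Z^m
\la{comm}
\ee
with multipliers ${\mathbb K}_{nm}$ of that degree. This applies to the map $\sigma\mapsto\na u$, which has degree zero.

We use the local existence and uniqueness of solutions with $\sigma$ bounded in $C^\alpha\cap L^1$, on a time interval which depends only on the norm of the datum (\cite{csun}; take the particle density there to be zero and use Remark \ref{damp}). Let $C^{\alpha,2}=C^\alpha\cap L^2$.
\begin{lemma}\la{persist}
Assume that $\sigma_0\in L^1$, and that $\langle x\rangle\na\sigma_0$ and all $Z^n\sigma_0$ belong to $C^{\alpha,2}$. Let $T$ be the maximal time of existence. On compact subintervals of $[0,T)$, $\langle x\rangle\na\sigma$ and $Z^n\sigma$ are bounded in $C^{\alpha,2}$, and $Z^n\na u$ and $Z^nw$ are bounded in $C^\alpha$. If $T<\infty$ then $\int_0^T\|\sigma\|_{L^\infty}dt=\infty$.
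\end{lemma}
\noindent{\bf Proof.} Multipliers of degree zero are bounded in the algebra $C^{\alpha,2}$. Because $u(x)=\int_0^1\na u(\theta x)x\,d\theta$, the functions $\pa_j\sigma$ and $x_i\pa_j\sigma$ solve a linear transport system whose right-hand side is a bounded operator in $C^{\alpha,2}$. By (\ref{avg}) and (\ref{comm}), $Z^nw$ and $Z^n\na u$ are controlled by $Z^m\sigma$, $m\le n$. For $|n|\ge2$ the equations for $Z^n\sigma$ are linear in the derivatives of order $|n|$, with coefficients and sources controlled by lower orders. The bounds follow by induction. The last statement follows from
\[
\fr{d}{dt}\|\sigma\|_{C^{\alpha,2}}\le C(\|\na u\|_{L^\infty}+\|\sigma\|_{L^\infty})\|\sigma\|_{C^{\alpha,2}},\qquad
\|\na u\|_{L^\infty}\le C+C\|\sigma\|_{L^\infty}\log(2+\|\sigma\|_{C^{\alpha,2}}).
\]

We take $\sigma_0=S_0\,e_z\otimes e_z$. Let $(r_0,z_0)$ be the label of the particle which is at $(r,z)$ at time $t$, and let
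\[
c=\log r_0,\quad s=\log z_0,\quad M=\fr{\pa(\xi,\zeta)}{\pa(c,s)},\quad
\lambda=\fr{\pa z}{\pa z_0},\quad q=\fr1\lambda\fr{\pa r}{\pa z_0},\quad e=e_z+qe_r .
\]
We regard these as functions of $(x,t)$, and $S_0$ is always evaluated at the label. The vector $e$ is tangent to the material lines which were vertical at time zero. We write
\[
\pa_e=e\cdot\na,\qquad \hat q=\fr zr q=\fr{M_{12}}{M_{22}}=-\fr{Z_2c}{Z_1c},\qquad \tau=\log(S_0\lambda),
\]
so that $z\pa_e=Z_2+\hat qZ_1$, and $\tau$ is the logarithm of the tension of these lines. Conservation of volume gives
\be
\det M=\fr{r_0^2z_0}{r^2z},\qquad \lambda=\fr z{z_0}M_{22}=\fr{r_0^2}{r^2}Z_1c,\qquad \div(\lambda e)=0.
\la{vol}
\ee
The stress and the force $f=\div\sigma$ are
\be
\sigma=S\,e\otimes e,\quad S=S_0\lambda^2,\qquad f=S\left((\pa_e\tau)e+(\pa_eq)e_r\right),
\la{force}
\ee
and the evolution is
\be
D_tc=D_ts=0,\quad D_tM=(Zw)M,\quad D_t\tau=D_t\log\lambda=\pa_eu_z,\quad D_tq=\pa_eu_r-q\,\pa_eu_z .
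\la{evol}
\ee

We describe now the initial data. We fix $\kappa>0$ with $\fr43(1-\kappa)>1+\alpha$ and put $b=1+1/\kappa$. An integer $\Lambda\ge1/\kappa$ and two small numbers $\e$, $\delta$ will be chosen later. Let
\[
\gamma=\fr43-\e,\qquad \Omega(r)=\fr{r^{b\e}}{1+r^{(b+1)\e}},\qquad k_0=\fr{\gamma^2}{4}\int_0^1\psi^\gamma(1-\psi^2)^{-\gamma/2}d\psi,
\]
\[
\tilde z^2=z^2+\delta^2\left(r/\langle r\rangle\right)^{2\Lambda},\qquad \tilde r^2=r^2+\delta^2\left(\tilde z/\langle\tilde z\rangle\right)^{2\kappa},
\]
and
\be
S_0(r,z)=k_0^{-1}z^2\,\tilde z^{\gamma-2}\,\tilde r^{-\gamma}\,\Omega(\tilde r)\,\langle\delta r\rangle^{-1}\langle\delta z\rangle^{-3}.
\la{data}
\ee
This function is integrable and smooth away from the origin. Near the origin $\tilde z$ is Lipschitz, $\tilde r\gtrsim\tilde z^\kappa$, and $|\na^jZ^nS_0|\lesssim\tilde z^{\gamma(1-\kappa)-j}$ for $j\le2$. So all $Z^nS_0$ belong to $C^{1+\alpha}$ when $\e$ is small. At infinity $S_0$ and these derivatives decay at least like $\langle r\rangle^{-7/3}\langle z\rangle^{-5/3}$, and therefore Lemma \ref{persist} applies.

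The derivatives of $\log S_0$ with respect to $(c,s)$, of any positive order, are bounded uniformly in $\e$ and $\delta$. We have $S_0=k_0^{-1}\vartheta\,(z_0/r_0)^\gamma\Omega(r_0)$, where $0<\vartheta\le1$. The function $\log\vartheta$ and its $(c,s)$ derivatives are of size $\delta$ outside the three sets of labels
\[
E_1=\{z_0\le\delta^{1/2}(r_0/\langle r_0\rangle)^\Lambda\},\quad E_2=\{r_0\le\delta^{1/2}(\tilde z_0/\langle\tilde z_0\rangle)^\kappa\},\quad E_3=\{r_0+z_0\ge\delta^{-1/2}\}.
\]
From (\ref{vol}) and $4-3\gamma=3\e$ we obtain the exact formula
\be
S=k_0^{-1}\vartheta\left(\fr zr\right)^\gamma W,\qquad W=\varpi\,M_{22}^2(\det M)^{\gamma-2},\qquad \varpi=\Omega(r_0)\left(\fr{r_0}r\right)^{3\e}.
\la{exact}
\ee
The plane is invariant, and on it $M_{22}=1$, $M_{12}=0$. On the plane we define
\be
A=c-\xi,\qquad J=M_{11},\qquad \nu=-w_1,\qquad \om=W=\Omega(r_0)e^{3\e A}J^{\gamma-2}.
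\la{plane}
\ee
These are functions of $(y,t)$, or of $(c,t)$. At a point $x$ off the plane, $\nu$ and $\om$ denote their values at $y=\log|x|$. They measure the rate of strain and the size of the stress at scale $|x|$.

\section{Bounds on the Stokes operator}
We consider stresses $\Sigma$ with the symmetries above and with components $\Sigma_{zz}$, $\Sigma_{rz}$, $\Sigma_{rr}$ only, and we use the norms
\[
\|\Sigma\|_{l,\rho}=\sup_{x}\sum_{|n|\le l}\fr{|Z^n\Sigma_{zz}|+\phi^{-1}|Z^n\Sigma_{rz}|+\phi^{-1}|Z^n\Sigma_{rr}|}{\psi\,\phi^{-1.74}\max(|x|/\rho,\rho/|x|)^{1/10}} .
\]
Such stresses may grow slowly at infinity. The velocity is then defined up to a multiple of $(-x_h,2z)$, by subtracting from the distant part of the kernel its Taylor polynomial of order one. This does not affect $Z^nw$ for $n\ne0$. We put
\[
\Phi_n=\phi^{\min(n_1,1)/4}\,\psi^{\min(n_2,1)/4}.
\]
\begin{lemma}\la{lin}
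Let $u$ be the velocity produced by $\Sigma$. For $|x|=\rho$, $1\le|n|\le l$ and $|m|\le l-1$,
\[
|Z^nw|\le C_l\Phi_n\|\Sigma\|_{l+2,\rho},\qquad |Z^m\pa_zu_r|\le C_l\|\Sigma\|_{l+2,\rho}.
\]
\end{lemma}
\begin{lemma}\la{ker}
There is a function $k$ with $|k(y)|\le Ce^{-|y|/2}$ and $\int k\,dy=k_0$ such that, if $|g(\xi)|\le Ce^{|\xi|/20}$, the velocity produced by $g(\xi)|z/r|^\gamma e_z\otimes e_z$ obeys $Z_1w_1=k*g$ on the plane.
\end{lemma}
We denote by $w^0$ the field $w$ produced by $\sigma^0=k_0^{-1}|z/r|^\gamma e_z\otimes e_z$. Its first derivatives $Zw^0$ are homogeneous of degree zero, that is, they are annihilated by $Z_1+Z_2$. The two lemmas imply therefore
\be
|Zw^0|\le C,\qquad |Z^nw^0|\le C_n(\phi\psi)^{1/4}\ \ (|n|\ge2),\qquad Z_1w^0_1=1\ \mbox{ on the plane.}
\la{hom}
\ee

\noindent{\bf Proof of Lemma \ref{lin}.} Let $\rho=1$ and $\|\Sigma\|_{l+2,1}=1$. We split $\Sigma$ with a smooth radial cutoff which equals one for $\fr14\le|x|\le4$ and is supported in a larger annulus. The remote part produces a velocity whose derivatives of order two and higher are bounded near $|x|=1$. The remaining part has a compactly supported force $F$, with $|Z^nF|\le Cr^{-1.74}$ for $|n|\le l+1$. The integral of $r^{-1.74}$ on a ball of radius $d$ is at most $Cd^{1.26}$, and the kernels given by (\ref{comm}) for the map $F\mapsto u$ are homogeneous of degree $-1$. Hence $Z^nu\in C^{1/4}$ for $|n|\le l+1$. Away from the axis $Z^nF$ is bounded, and there $Z^nu\in C^{1+1/4}$. Using the first formula in (\ref{avg}) near the axis and the second near the plane, we see that $Z^nw\in C^{1/4}$ for $|n|\le l$. If $g$ is bounded and $Z_1g$ is continuous, then $Z_1g$ vanishes on the axis, and the same is true of $Z_2g$ on the plane. This gives the factor $\Phi_n$. Near the axis the second bound follows from $\pa_zu_r=(r/z)Z_2w_1$.

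\medskip
\noindent{\bf Proof of Lemma \ref{ker}.} Let $u$ be the velocity produced by the stress $|z|^\gamma e_z\otimes e_z$ times the area measure of the cylinder $r=1$, and let $k(y)=Z_1w_1(e^y,0)$. The formula follows by scaling and superposition. On the plane
\[
|k|\le2|\na u|\le C\int_{r'=1}\fr{|z'|^\gamma}{|x-x'|^3}\le C\min(1,r^{\gamma-2}),
\]
because $1<\gamma<2$, and $|k|\le Cr$ for small $r$ because $u$ is smooth there. Next, $\int k\,dy=-w_1(0)=\fr12\pa_zu_z(0)$. The $zz$ entry of the Oseen tensor is $(1+\psi^2)/(8\pi|x|)$. Its second derivative in $z$ is $(1-12\psi^2+15\psi^4)/(8\pi|x|^3)$. In spherical coordinates we find
\[
\int k\,dy=\fr14\int_0^1(1-12\psi^2+15\psi^4)\,\psi^\gamma(1-\psi^2)^{-\gamma/2}d\psi .
\]
The averages of $\psi^2$ and $\psi^4$ with respect to the weight $\psi^\gamma(1-\psi^2)^{-\gamma/2}$ are $\fr{1+\gamma}3$ and $\fr{(1+\gamma)(3+\gamma)}{15}$. The result follows from
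\[
1-4(1+\gamma)+(1+\gamma)(3+\gamma)=\gamma^2 .
\]

\section{Bounds on paths}
We consider the solution with initial data (\ref{data}) on a time interval $[0,t_1]$, $t_1<T$. High derivatives are measured by
\[
\D=1+\sum_{1\le|n|\le30}\left(|Z^n\tau|+|Z^nq|+|Z^nc|+|Z^ns|\right),
\]
\[
N_1=\sup_{t,Q}\|\D\|_{L^2(Q,\,d\xi d\zeta)},\qquad N_2^2=\sup_{t,\rho}\fr1{\rho^3\om(\log\rho,t)}\int_{r<2\rho,\ \rho<z<2\rho}S\D^2dx .
\]
Here $t\le t_1$, $\rho>0$, and $Q$ ranges over the unit squares in the variables $(\xi,\zeta)$ which meet $\{h\le1\}$. We put $c_-=\max(-c,0)$ and
\[
\bar\nu=\nu+\e,\qquad \bar\om=\om+\e^3e^{-\e^2|y|}.
\]
We make the following hypotheses on $[0,t_1]$:
\begin{align}
&t_1\le2,\qquad \int_0^{t_1}\om\,dt\le K_0\ \mbox{ along every path},\qquad |A|\le K_0(\e^{-1}+c_-),\tag{H1}\\
&|\pa_y\log\om|\le\e^{1/2},\qquad \om\le6\e\bar\nu,\tag{H2}\\
&|\log M_{22}|+|\log\det M|+\sum_{|n|\le17}\left(|Z^nM|+|Z^nq|\right)\le K_1,\tag{H3}\\
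&N_1+N_2\le K_2.\tag{H4}
\end{align}
\begin{prop}\la{boot}
The numbers $K_0$, $\Lambda$, $K_1$, $K_2$, $\e$, $\delta$ can be chosen, in this order, so that (H1)--(H4) hold for $t_1=0$, and so that whenever they hold, they hold with all right-hand sides multiplied by $\fr34$.
\end{prop}
The proof takes this section and the next. We let $\Lambda$ be the smallest integer larger than $3K_0+1/\kappa$. Constants $C$ depend only on $\alpha$, constants $L$ may depend also on $K_0$ and $K_1$, and constants $K$ may depend also on $K_2$. None of them depends on $\e$, $\delta$ or $t_1$. We write $O(F)$ for a quantity bounded by $KF$, and $o(F)$ for one bounded by $F$ times a number which tends to zero with $\e$. It is understood that $\delta$ is small depending on $\e$.

By (H3) and (\ref{vol}), $L^{-1}\le Z_1c\le L$, $|\hat q|\le L\psi$, and the $Z$ derivatives of $\tau$, $c$, $s$, $\log\lambda$ and $\hat q$ of orders $1$ to $17$ are bounded by $L$. In the expansions by the Leibniz and chain rules which occur below, at most one factor in each product has order larger than $17$. For instance,
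\be
|Z^n\log\lambda|+S^{-1}|Z^nS|\le L\D\quad(1\le|n|\le30),\qquad |Z^n\hat q|\le L\D\quad(|n|\le29).
\la{leib}
\ee

\begin{lemma}\la{vel}
Assume (H1)--(H4). For $1\le|n|\le18$,
\be
|Z^nw|\le K\om\Phi_n,\qquad w=\nu\,(-1,2)+O(\om),
\la{crude}
\ee
\be
Z^nw=\om Z^nw^0+o(\bar\om),\qquad -\pa_y\nu=\om+o(\bar\om),
\la{fine}
\ee
\be
|\pa_y^2\nu|\le C\int e^{-|y-y'|/2}|\pa_y\om(y')|\,dy'+K\e^{3/4}\bar\om .
\la{second}
\ee
Moreover,
\be
\om\phi^{1/40}\le Kr_0^{2\e}\ \mbox{ for labels in }E_2,\qquad \om\le K\delta^{\e/2}\ \mbox{ for labels in }E_3,
\la{exc}
\ee
and $h\le-10$ for labels in $E_1$. Finally, $Z^nM=o(1)$ for $1\le|n|\le17$, and the left-hand side of (H3) is bounded in terms of $K_0$ alone.
\end{lemma}
\noindent{\bf Proof.} {\em Rough bounds.} We have $|Z_2c|\le L\psi$, and so $|Z_1\log\varpi|\le L\e$ and $|Z_2\log\varpi|\le L\e\psi$. We join $(r,z)$ to $(|x|,z)$ and then to $(|x|,0)$. Integrating along this line we obtain
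\be
L^{-1}\phi^{L\e}\om\le W,\,\varpi\le L\phi^{-L\e}\om,\qquad S\le L\om\,\psi^{5/4}\phi^{-7/5}.
\la{size}
\ee
On a unit square $Q$ in $\{h\ge0\}$ the function $S$ is comparable to a constant, and (H4) gives
\[
S\|\D\|_{L^2(Q)}\le K(S\om)^{1/2}\phi^{-1}\le K\om\phi^{-1.7}.
\]
On the other squares we use $N_1$. By (\ref{leib}), the Sobolev inequality on $Q$ and (H2),
\be
\|\sigma\|_{27,\rho}\le K\om(\log\rho).
\la{s27}
\ee
Lemma \ref{lin} gives the first part of (\ref{crude}), and $Z^m\pa_zu_r=O(\om)$ for $|m|\le17$. The second part of (\ref{crude}) follows by integration along the same line, because $w_2=2\nu+\pa_y\nu$ on the plane.

\smallskip
{\em The lines stay nearly vertical.} By (\ref{crude}) and (H2), $D_th\ge2\bar\nu-3\e$. So $h+3\e t$ increases along paths, and
\be
\om\le3\e\,D_t(h+3\e t).
\la{clock}
\ee
With $\ell=1+|\log\phi|$, it follows that along paths
\be
\int_0^t\om(\phi\psi)^{1/4}dt'\le C\e,\qquad \int_0^t\om\psi^{1/4}dt'\le C\e\,\psi^{1/4}\ell .
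\la{cross}
\ee
Every term of $D_tZ_2M=(Zw)Z_2M+(Z_2Zw)M-Z_2w\cdot ZM$, except the first, is $O(\om\psi^{1/4})$. By (H1) and (\ref{cross}), $|Z_2M|\le K\e\psi^{1/4}\ell$. Integrating in $\zeta$ at fixed $r$ we get
\be
|\hat q|+|\log W-\log\om(\xi)|\le K\e\ell^2 .
\la{vert}
\ee
For $|n|\le17$ the equation for $q$ gives $D_tZ^nq=-3\bar\nu Z^nq+O(\om+\e)$, and therefore, by (H2),
\be
|Z^nq|\le K\e .
\la{qsmall}
\ee

{\em The exceptional labels.} We claim that for labels in $E_1\cup E_2\cup E_3$
\be
\om(\phi\psi)^{1/40}\le\e\bar\om .
\la{negl}
\ee
While $h\le1$, the coordinate $\xi$ of a particle differs by at most $K$ from that of the particle on the plane with the same $c$. For a label in $E_1$, (\ref{vol}), (H1) and the choice of $\Lambda$ give, as long as $h\le1$,
\[
h=s-c+3(c-\xi)-\log\det M\le\tfrac12\log\delta+K/\e .
\]
So this holds at all times, and $\psi$ is as small as we wish.

Let $c_y$ be the label of the particle which is on the plane at position $y$. From (H1) and $L^{-1}\le J\le L$ we have $|c_y-y|\le K/\e$ for $y\ge0$, and $c_y\le y/K+K/\e$ for $y\le0$. Because $\nu$ vanishes at $y=\infty$ and $\pa_y\nu=O(\om)$, we obtain
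\be
\om\le Ke^{-\e y},\qquad |w|\le K/\e\qquad\mbox{for }y\ge0.
\la{far}
\ee
A particle with label in $E_3$ stays therefore in $|x|\ge e^{-K/\e}\delta^{-1/2}$, which proves (\ref{exc}) and (\ref{negl}) for it. For a label in $E_2$ we have $r_0\le\delta^{1/2}$ and $r_0\le z_0^\kappa$. By (\ref{vol}),
\[
\varpi\le Kr_0^{b\e}(r_0/z_0)^\e\phi^{-\e}\le Kr_0^{2\e}\phi^{-\e},
\]
and (\ref{exc}) follows from (\ref{size}). For $y\ge0$ we get (\ref{negl}) from the geometric mean of (\ref{exc}) and (\ref{far}). For $y\le0$ we use $c\le c_y+K$, which gives $r_0^{2\e}\le K\delta^{\e/2}e^{\e y/K}$.

\smallskip
{\em Refined bounds.} Let $\sigma^\flat=\om(\xi)\sigma^0$. By (\ref{exact}), (\ref{vert}), (\ref{qsmall}) and (\ref{negl}), $\|\sigma-\sigma^\flat\|_{0,\rho}\le K\e\bar\om(\log\rho)$. The bound on $N_1$ controls $27$ derivatives of $\log W$ up to the plane, so $\sigma^\flat$ obeys (\ref{s27}) as well. Interpolation on unit squares gives
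\[
\|\sigma-\sigma^\flat\|_{l,\rho}\le K\e^{1-l/27}\bar\om(\log\rho).
\]
With $l=4$, Lemmas \ref{lin} and \ref{ker} give (\ref{second}). By (H2) and interpolation, $\|\sigma^\flat-\om(\log\rho)\sigma^0\|_{20,\rho}=o(\om(\log\rho))$. With $l=20$, Lemma \ref{lin} and (\ref{hom}) give (\ref{fine}).

In particular $|Zw|\le C\bar\om$, so $M$ and $\log\det M$ are bounded in terms of $K_0$. The same is true of $\log M_{22}$, because $D_t\log M_{22}=Z_2w_2+\hat qZ_1w_2$ and the last term is $O(\om\psi\phi^{1/4})$. For $2\le|n|\le18$ the integral of $|Z^nw|$ along paths is $o(1)$, by (\ref{hom}), (\ref{fine}) and (\ref{cross}). Differentiating the equation for $M$ we deduce $Z^nM=o(1)$ for $1\le|n|\le17$. Together with (\ref{qsmall}) this ends the proof.

\medskip
The growth of the solution is measured by
\[
\mu=\e\int_y^\infty\om\,dy',\qquad \mu_*=\e\int_{-\infty}^\infty\om\,dy',\qquad \mu_-=\mu_*-\mu .
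\]
These are finite, because $A$ is bounded for $t\le t_1$ by Lemma \ref{persist}.
\begin{lemma}\la{ode}
Assume (H1)--(H4). Then
\be
\e\nu=\mu+o(\mu+\e^2),\qquad \om\le3\mu,\qquad \mu_*\ge\tfrac12,\qquad 1.35\mu_*^2\le\fr{d\mu_*}{dt}\le2.2\mu_*^2 .
\la{ric}
\ee
Also $t_1\le\fr32$, $\int\om\,dt\le C$ along every path, $|A|\le C(\e^{-1}+c_-)$, and $|\pa_y\log\om|\le K\e^{3/4}$.
\end{lemma}
\noindent{\bf Proof.} The first relation is the integral of (\ref{fine}). Let a dot denote the time derivative at fixed $c$ on the plane. Then $\dot A=\nu$ and
\be
\dot J/J=-\pa_y\nu=\om+o(\bar\om),
\la{jeq}
\ee
so that $J\ge1-\e^3$. By (H2), $\om\le7(\mu+\e^2)$. From (\ref{plane}) we obtain
\[
(\log\om)^{\textstyle\cdot}=3\mu-\tfrac23\om+o(\mu+\e^2),\qquad (\log(\om J))^{\textstyle\cdot}=3\mu+\tfrac13\om+o(\mu+\e^2).
\]
We have $d\mu=-\e\om J\,dc$. Using $\mu$ as the variable of integration,
\[
\dot\mu=\int_0^\mu(3\mu'+\tfrac13\om')\,d\mu'+o(\mu^2+\e^2\mu),\qquad
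\dot\mu_-=\int_\mu^{\mu_*}(3\mu'+\tfrac13\om')\,d\mu'+o((\mu_*+\e^2)\mu_-).
\]
Therefore $(\log(\om/\mu))^{\textstyle\cdot}\le1.6\mu-\fr23\om+\e^2$. At time zero $\om\le\mu$, because $r^\e\Omega(r)$ is increasing. It follows that $\om\le3\mu$, and then
\[
1.4\mu-\e^2\le\dot\mu/\mu\le2.1\mu+\e^2 .
\]
Because $\mu_*(0)\ge\fr12\int_0^\infty e^{-v}dv=\fr12$, we obtain (\ref{ric}) and $t_1\le\fr32$.

The ratio $\Theta=\mu_-/\mu$ obeys
\be
(\log\Theta)^{\textstyle\cdot}\ge\tfrac32(\mu_*+\mu)-2.1\mu-o(\mu_*)\ge0.8\mu_*=0.8\mu(1+\Theta).
\la{theta}
\ee
Along a path on the plane we have therefore
\[
\int\min(\mu,\mu_-)\,dt\le1.25\int_0^\infty\fr{\min(1,\Theta)}{\Theta(1+\Theta)}d\Theta\le2 .
\]
Now $\pa_cA=1-J\le\e^3$ and $\om J\ge\fr12\Omega e^{3\e A}$. Integrating over the labels in $[c-1/\e,c]$ we see that $\om\le2\Omega e^{3\e A}\le C\mu_-$. So $\int\om\,dt\le C$ on the plane, and $J\le C$ by (\ref{jeq}). For $c\ge0$ we have $\Theta\ge1/C$ at time zero, hence at all times. For these labels $\int\mu\,dt\le C$ and $|A|\le C/\e$. The bound on $A$ for $c<0$ follows from $|\pa_cA|\le C$.

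We consider next a path off the plane. Up to the first time when $h\ge0$, its coordinate $y$ is within $K$ of that of a path on the plane, and this part of $\int\om\,dt$ is bounded by (H2). Afterwards $h\ge-1$ and $|y-\zeta|\le2$, so we may evaluate $\om$, $\mu$, $\nu$ and $\Theta$ at $\zeta$ instead of $y$. Along the path
\[
\fr{d\Theta}{dt}=\dot\Theta+\e(w_2+\nu)\fr{\om\mu_*}{\mu^2},\qquad \e(w_2+\nu)\ge2\mu-\e^2 .
\]
While $\Theta\le2$ we have $\mu\ge\fr16$ and $d\Theta/dt\ge\om$. When $\Theta\ge2$, (\ref{theta}) and $\om\le3\mu$ give $\fr d{dt}\log\Theta\ge0.7\mu(1+\Theta)$. In both ranges $\int\om\,dt\le C$.

It remains to bound $d=|\pa_c\log J|$. By (\ref{plane}), $|\pa_y\log\om|\le Cd+K\e$, and by (H2), $|\pa_y\log J|\le2\e^{1/2}$. Let $P$ be a large constant and let $d_*$ be the supremum of $dJ^{-P}$ in $c$ and $t$. From (\ref{jeq}) and (\ref{second}),
\[
\dot d\le J|\pa_y^2\nu|\le C\om J^Pd_*+K\e^{3/4}\bar\om ,
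\]
where $C$ does not depend on $P$ if $\e$ is small. By (\ref{jeq}), $\int_0^t\om J^Pdt'\le(2/P+o(1))J^P$. Because $d=0$ at time zero, we get $d_*\le(2C/P+o(1))d_*+K\e^{3/4}$. We take $P=4C$, and the lemma is proved.

\medskip
Lemma \ref{ode} determines $K_0$ and improves (H1) and (H2). Lemma \ref{vel} then determines $K_1$ and improves (H3).

\section{Bounds on high derivatives}
The two lemmas of this section determine $K_2$ and improve (H4).
\begin{lemma}\la{up}
If (H1)--(H4) hold, then $N_1\le L$.
\end{lemma}
\begin{lemma}\la{down}
If (H1)--(H4) hold, then $N_2\le L(1+N_1)$.
\end{lemma}
\noindent{\bf Proof of Lemma \ref{up}.} We differentiate (\ref{evol}) in the region $h\le7$ and use (\ref{fine}) for the factors of low order. The only coefficient which is not bounded by $L\bar\om$ is $\pa_ru_r-\pa_zu_z=-3\nu+O(\om)$, which multiplies $Z^nq$ in its own equation. It is at most $3\e$. Hence
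\be
D_t\D\le L(\bar\om+\e)\D+L\,{\mathcal U},\qquad {\mathcal U}=\sum_{1\le|n|\le30}\left(|Z^n\na u|+|Z^nw|\right).
\la{dup}
\ee
We claim that for unit squares $Q$ and small $a>0$,
\be
\|{\mathcal U}\|_{L^2(Q)}\le K\om\ \mbox{ if }Q\subset\{h\le7\},\qquad \|{\mathcal U}\|_{L^2(Q)}\le(L_a+LaN_1)\om\ \mbox{ if }Q\subset\{z\le ar/100\},
\la{uest}
\ee
where $L_a$ depends on $a$, $K_0$ and $K_1$. By (\ref{avg}), and because $w_1$ is an entry of $\na u$, it is enough to bound $Z^n\na u$. Let us prove the second inequality, scaling so that $r\sim1$ on $Q$. We cut off smoothly the part of $\sigma$ located in $r'\sim1$, $|z'|\le a$. The rest of $\sigma$ is separated from $Q$, and contributes at most $L_a\om$ by (\ref{size}). We decompose the first part in dyadic pieces at heights $z'\le a$. The $Z$ derivatives of such a piece have norm at most $L\om N_1z'^{\gamma+1/2}$ in $L^2(dx)$. We use (\ref{comm}). If $z'$ is comparable to the height $z$ of $Q$, boundedness in $L^2(dx)$ gives a contribution $L\om N_1z'^\gamma$. Otherwise the kernels have norm at most $C/\max(z,z')$ in $L^1(dx_h)$, and Young's inequality gives the same bound. The sum is at most $L\om N_1a$. The first inequality is proved in the same way, with a fixed large $a$ and (H4).

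Let $Q$ be one of the squares in the definition of $N_1$, at time $t$. Its preimages at earlier times lie in $\{h\le4\}$ and have diameter at most $L$, and the Jacobians are bounded by (H3). By (\ref{clock}), the integral of $\om$ over the times at which the second inequality in (\ref{uest}) does not apply is at most $L_a\e$. Integrating (\ref{dup}) and using (H1) we obtain
\[
N_1\le L_a+LaN_1+KL_a\e .
\]
We fix $a=1/(2L)$, and the lemma follows.

\medskip
\noindent{\bf Proof of Lemma \ref{down}.} We fix a time and a radius $\rho$, and we change the units of length and time so that $\rho=1$ and $\om(\log\rho)=1$. The symbol $r_0$ keeps its original meaning, and $\nu$ denotes the number $\nu(\log\rho)$. We work in the cylinder $\Cy=\{r<8,\ \fr18<z<8\}$, and $\|\cdot\|$ is the norm in $L^2(dx)$. In a neighborhood of $\Cy$, by (\ref{size}), (H4) and the Sobolev inequality in $x_h$,
\be
S\le Kr^{-7/5},\qquad \|S^{1/2}\D\|\le K,\qquad \|r^{-7/10}g\|\le C\|g\|_{H^1}.
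\la{hardy}
\ee
Thus functions which are $O(S\D)$ are bounded in $H^{-1}$. This is the case of $Z^mf$ for $|m|\le29$. Let $v=u-\nu(-x_h,2z)$, which is $O(1)$ by (\ref{crude}). Using (\ref{comm}) for the nearby part of $f$, and subtracting a constant from $p$, we obtain
\be
\|Z^m\na v\|_{L^2(\Cy)}+\|Z^mp\|_{L^2(\Cy)}\le K,\qquad |m|\le29.
\la{low}
\ee

{\em The radial profile and the shear.} Let $\beta=-Z_1\log S$. We claim that in $\Cy$
\be
-Kr_0^{2\e}{\bf 1}_{E_2}\le\beta\le2.4 .
\la{beta}
\ee
Labels in $E_1$ do not occur in $\Cy$. Outside $E_2\cup E_3$ we have $\beta=\gamma+o(1)$, by (\ref{exact}) and $ZM=o(1)$. For a label in $E_2\cup E_3$, let $I=\int\om\phi^{1/4}dt$ along its path. The quantities $Z_1c-1$, $Z_1s$ and $Z_1\log\lambda$ vanish at time zero, and by (\ref{crude}) their material derivatives are $O(\om\phi^{1/4})$. So $\beta=-\pa_c\log S_0+O(I)$. By (\ref{data}), outside $E_1$ the number $-\pa_c\log S_0$ lies between $0$ and $\fr73+o(1)$, and it is at least $1$ outside $E_2$. Now (\ref{exc}) gives (\ref{beta}).

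The vertical component of the Stokes equation is
\[
-r^{-1}\pa_r(r\pa_ru_z)=f_z+\pa_z^2u_z-\pa_zp .
\]
Here $f_z=O(S)$ and $\pa_z^2u_z=O(1)$. Also $\pa_zp=O(1)$, because $\Delta\pa_zp=\pa_z^2f_z+\na_h\cdot\pa_zf_h$ with $\pa_z^2f_z=O(r^{-7/5})$ and $\pa_zf_h=O(r^{-2/5})$. For $r'<r$, the geometric mean of the bounds given by (\ref{hardy}) and (\ref{beta}) is $S(r')\le KS(r)^{1/2}(r/r')^{1.2}r'^{-0.7}$. Integrating from the axis we get
\be
|\pa_ru_z|\le K(1+r^{1/4}S^{1/2}).
\la{shear}
\ee

{\em Good unknowns.} For $1\le|n|\le30$ and a scalar $\varphi$ we define
\[
\eta^{(n)}=-\fr{Z^nc}{Z_1c},\qquad \varphi^{(n)}=Z^n\varphi+\eta^{(n)}Z_1\varphi,
\]
and we introduce the vectors
\[
B^n=\tau^{(n)}e+q^{(n)}e_r,\qquad V^n=(rZ^nw_1)e_r+(zZ^nw_2)e_z .
\]
These unknowns control $\D$. Indeed, let $\D_j$ be defined like $\D$ with $|n|\le j$, and let $|n|=j$. Applying $Z^n$ to $\log\lambda=\tau-\log S_0$ and to $\log Z_1c=\log\lambda+2\xi-2c$ we find, up to errors bounded by $L\D_{j-1}$,
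\be
(Z_1+2)\eta^{(n)}=-(\log\lambda)^{(n)}=-\tau^{(n)}+(\pa_s\log S_0)s^{(n)}.
\la{etaeq}
\ee
The inverse of $Z_1+2$ is $g\mapsto\int_0^1g(\theta r)\theta\,d\theta$. It has norm at most $2$ in $L^2((0,2),Sr\,dr)$, because $\beta\ge-1$. By induction on $j$,
\be
\int_{r<2,\,1<z<2}S\D^2dx\le L+L\sum_n\int_{r<2,\,1<z<2}S\left(|B^n|^2+|s^{(n)}|^2\right)dx .
\la{recover}
\ee

Applying $Z^n$ to $z\pa_ec=0$ gives $z\pa_e\eta^{(n)}=Z^n\hat q+O(\D)$. It follows that
\be
Z^n(z\pa_e\varphi)=z\pa_e\varphi^{(n)}+O(\D),\qquad \varphi=\tau,\,q,
\la{along}
\ee
and then, by (\ref{force}),
\be
Z^nf=\div(SB^n\otimes e)+O(S\D).
\la{topf}
\ee
We need also
\be
\div B^n=O(\D).
\la{divb}
\ee
To see this we write $\div(\lambda e)=0$ as
\[
(Z_1+2)\hat q=-z\pa_e\tau+(\pa_s\log S_0)/M_{22}.
\]
The last term has $Z$ derivatives $O(\D)$ up to order $30$, because $\log M_{22}=\log\lambda+s-\zeta$. So $Z_1Z^m\hat q=O(\D)$ for $|m|\le29$, and $(Z_1+2)Z^n\hat q=-z\pa_e\tau^{(n)}+O(\D)$. By (\ref{etaeq}), $Z_1\eta^{(n)}=O(\D)$. Therefore
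\[
\div(q^{(n)}e_r)=z^{-1}(Z_1+2)Z^n\hat q+O(\D)=-\pa_e\tau^{(n)}+O(\D),
\]
which is (\ref{divb}).

We turn to the evolution. Let
\[
\V=\sum_{1\le|m|\le30}|V^m|+\sum_{1\le|m|\le29}|Z^mw_1| .
\]
The commutator of $Z^n$ with $D_t$ contains one term which is not $O(\D+\V)$, namely $-(Z^nw_1)Z_1\varphi$. It cancels in $\varphi^{(n)}$, and so
\[
D_t\varphi^{(n)}=Z^nD_t\varphi+\eta^{(n)}Z_1D_t\varphi+O(\D+\V),\qquad\varphi=\tau,\,q,\,s.
\]
We insert $D_t\tau=w_2+z\pa_ew_2$ and $D_tq=q(w_1-w_2)+r\pa_ew_1-qz\pa_ew_2$. Using $(r/z)Z^n\hat q=q^{(n)}+O(r\D)$ and $r\pa_ru_z=O(1)$, we find, up to errors $O(\D+\V)$,
\[
D_t\tau^{(n)}=\pa_eV^n_z+q^{(n)}\pa_ru_z,\qquad D_tq^{(n)}=\pa_eV^n_r-q\pa_eV^n_z-3\nu q^{(n)},\qquad D_ts^{(n)}=0 .
\]
Because $D_te=(-3\nu q+O(1))e_r$, we obtain
\be
D_tB^n=\pa_eV^n-3\nu B^n_re_r+B^n_r(\pa_ru_z)e+O(\D+\V).
\la{beq}
\ee

{\em Dissipation.} The field $V^n$ is divergence-free, and it equals $Z^nv$ plus a combination with constant matrix coefficients of $Z^mv$, $|m|<|n|$. By (\ref{low}) and (\ref{topf}),
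\be
-\Delta V^n+\na P^n=\div(SB^n\otimes e)+R^n,\qquad \|V^n\|_{L^2(\Cy)}+\|R^n\|_{H^{-1}(\Cy)}\le K.
\la{veq}
\ee
Let $\chi=\chi_1(r)\chi_2(z)$ be a smooth cutoff, where $\chi_1$ is nonincreasing, equal to one on $[0,2]$ and to zero for $r\ge4$, and $\chi_2$ equals one on $[1,2]$ and is supported in $[\fr12,4]$. Let $G^2=\sum_n\|\chi\na V^n\|^2$. The first average in (\ref{avg}) is bounded in $L^2(\chi_1^2r^{-7/5}r\,dr)$, so by (\ref{hardy})
\be
\|\chi S^{1/2}\V\|\le K(1+G).
\la{vbound}
\ee
Let ${\mathbb B}$ be Bogovskii's right inverse of the divergence in $\Cy$. It maps functions of mean zero in $H^1_0$ boundedly to $H_0^2$ (\cite{g}, Section III.3). We test (\ref{veq}) with the divergence-free field $\chi^2V^n-{\mathbb B}(V^n\cdot\na\chi^2)$. The corrector has norm at most $K(1+G)$ in $H^2_0$. Its contribution to the viscous term is bounded after an integration by parts, and its contribution to the stress term is bounded by (\ref{hardy}). We obtain
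\be
G^2+\sum_n\int\chi^2S\,B^n\cdot\pa_eV^n\,dx\le K(1+G).
\la{diss}
\ee

{\em The radial component.} The shear in (\ref{beq}) need not be bounded by a multiple of $\nu$. It multiplies only $B_r^n$, and for this component we prove a better estimate. With $g=\chi SB^n$, we claim that
\be
\|r^{1/4}g_r\|\le K(1+G).
\la{bend}
\ee
We write $g=\na\pi+H$ in $\Rr^3$, with $\div H=0$. Let $U$ be a divergence-free test field in $\Rr^3$. We test (\ref{veq}) with $\chi U-{\mathbb B}(U\cdot\na\chi)$ and argue as above. Because $\|Sq\D\|\le K$, we may replace $\pa_e$ by $\pa_z$, and we get
\[
\left|\int g\cdot\pa_zU\,dx\right|\le K(1+G)\|\na U\| .
\]
This bounds $\|\pa_z(-\Delta)^{-1/2}H\|$. The field $H$ is axisymmetric, without swirl and divergence-free, so its Fourier transform is orthogonal to the frequency and lies in the vertical plane through it. The last norm is therefore equal to $\|H_r\|$, and
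\be
\|H_r\|\le K(1+G).
\la{hr}
\ee
By (\ref{divb}), $\pi$ solves in $\Cy$
\be
\Delta\pi+\fr\beta r\pa_r\pi=-\fr\beta rH_r+O(S\D).
\la{pieq}
\ee
We multiply by $\tilde\chi\Psi r\pa_r\pi$, where $\tilde\chi\in C_0^\infty(\Cy)$ is a cutoff equal to one near the support of $\chi$, and
\[
\Psi=10-r^{1/2}-\fr{r_0^\e}{1+r_0^\e}.
\]
There is no boundary term at the axis, because $\na\pi\in L^2$. On the support of $\na\tilde\chi$ we have $|\na\pi|\le C\|g\|_{L^1}\le K$. So, up to $O(1)$, the left-hand side of (\ref{pieq}) yields
\[
\int\tilde\chi\left[\left(\beta\Psi-\tfrac12Z_1\Psi\right)(\pa_r\pi)^2+\left(\Psi+\tfrac12Z_1\Psi\right)(\pa_z\pi)^2-r(\pa_z\Psi)\pa_r\pi\,\pa_z\pi\right]dx .
\]
Now $-Z_1\Psi=\fr12r^{1/2}+\e r_0^\e(1+r_0^\e)^{-2}Z_1c$. Where $\beta<0$ we have $r_0\le\delta^{1/2}$ and $|\beta|\le Kr_0^{2\e}$, by (\ref{beta}), so the second term dominates $|\beta|$ when $\delta$ is small. Hence
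\[
\beta\Psi-\tfrac12Z_1\Psi\ge|\beta|+\tfrac14r^{1/2},\qquad \Psi+\tfrac12Z_1\Psi\ge1,\qquad|\pa_z\Psi|\le K\e .
\]
By the Schwarz inequality,
\[
\int\tilde\chi\,(|\beta|+r^{1/2})(\pa_r\pi)^2dx\le K\left(1+\|H_r\|^2+\|r^{3/4}S\D\|^2\right).
\]
The last norm is $O(1)$ by (\ref{hardy}). Together with (\ref{hr}) this proves (\ref{bend}). By (\ref{shear}) and (\ref{bend}),
\be
\int\chi^2S\,|B^n_r|\,|\pa_ru_z|\,|B^n|\,dx\le K+K\|r^{1/4}g_r\|\,\|S^{1/2}\D\|\le K(1+G).
\la{bad}
\ee

{\em The energy inequality.} We return to the original units, and we let the radius move according to $d\rho/dt=2\nu\rho$, with any prescribed value at the final time. Let $\chi=\chi_1(r/\rho)\chi_2(z/\rho)$ and
\[
{\mathcal E}=\fr1{\om\rho^3}\sum_n\int\chi^2S\left(|B^n|^2+|s^{(n)}|^2\right)dx ,
\]
where $\nu$ and $\om$ are evaluated at $\log\rho$. We differentiate each factor. By (\ref{beq}), (\ref{vbound}), (\ref{diss}) and (\ref{bad}), and because $\nu\ge-\e$, the derivatives of $B^n$ and $s^{(n)}$ contribute at most
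\[
\om\left(K(1+G)-2G^2\right)+K\e\le K\om+K\e .
\]
Next, $D_t\chi^2=-3\nu Z_1\chi^2+O(\om)$, and $Z_1\chi$ is supported in $\{h\le1\}$. This contributes at most $L\bar\nu N_1^2+K\om$. Finally,
\[
D_t\log S=4\nu+O(\om),\qquad \fr d{dt}\log(\om\rho^3)=6\nu+o(\bar\nu)+O(\e),
\]
by (\ref{plane}) and (H2). Because $6>4$, the weight produces damping, and
\[
\fr{d{\mathcal E}}{dt}\le-\bar\nu{\mathcal E}+L\bar\nu N_1^2+K\om+K\e .
\]
We have ${\mathcal E}(0)\le L$, $\om\le6\e\bar\nu$ and $t\le2$. So ${\mathcal E}\le L+LN_1^2+K\e$, and the lemma follows from (\ref{recover}).

\medskip
To finish the proof of Proposition \ref{boot} we check the hypotheses for $t_1=0$. At that time $M={\mathbb I}$, $q=0$ and $\D\le L$, and only the second inequality in (H2) is not immediate. In Lemma \ref{vel} this inequality was used only to integrate in time. So (\ref{fine}) holds at time zero without it, and the inequality follows from $\e\nu=\mu+o(\mu+\e^2)$ and $\om\le\mu$.

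\section{Blow up}
\noindent{\bf Proof of Theorem \ref{main}.} We fix the parameters as in Proposition \ref{boot}. By Lemma \ref{persist}, all $Z^nw$ and $Z^n\na u$ are bounded on compact subintervals of $[0,T)$. Because $\pa_t=D_t-w\cdot Z$, the equations (\ref{evol}) show that the quantities in (H1)--(H3), as well as $\log\D$ and $\log(S/\om)$, are continuous in time, uniformly in space, on an interval slightly longer than any on which the hypotheses hold. Also $\bar\nu\ge\e/2$ by (\ref{ric}). By continuity, the hypotheses hold for all $t_1<T$. Lemma \ref{ode} gives $T\le\fr32$, and Lemma \ref{persist} gives the regularity of the solution and $\int_0^T\|\sigma\|_{L^\infty}dt=\infty$. The stress is nonnegative by (\ref{force}).

If the increasing function $\mu_*$ were bounded, then $D_t\log\lambda=2\nu+O(\om)$ would be bounded, by (\ref{ric}), and so would be $\sigma=S_0\lambda^2e\otimes e$. Thus $\mu_*\to\infty$ as $t\to T$, and (\ref{ric}) gives
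\[
\fr1{2.2(T-t)}\le\mu_*(t)\le\fr1{1.35(T-t)} .
\]
The rate of strain at the origin is
\[
\pa_zu_z(0,t)=2\lim_{y\to-\infty}\nu(y,t)=(2+o(1))\,\e^{-1}\mu_*(t),
\]
which proves the two-sided bound.

It remains to bound $\lambda$ on a compact set which does not contain the origin. Where $z\le r$ we use $\log\lambda=2(c-\xi)+O(1)$ and the bound on $A$ in (H1). Where $z\ge r$ we use $|Z_2\log\lambda|\le L$, and the fact that $\log\lambda$ is bounded for $z\ge e^{K/\e}$, by (\ref{far}). This concludes the proof.

\medskip
\noindent{\bf Proof of Corollary \ref{infl}.} Let $\sigma$ be the solution of Theorem \ref{main}, and let $t_*<T$ be such that $\|\sigma(t_*)\|_{L^\infty}\ge N+1$. The function $\Gamma\tilde\sigma(x,\Gamma t)$ solves (\ref{stokes}), (\ref{full}) if $\tilde\sigma$ solves (\ref{stokes}), (\ref{sigeq}) with the additional term $\Gamma^{-1}(\na\tilde u+(\na\tilde u)^T-\tilde\sigma)$. By cutoff and mollification we choose a nonnegative $\tilde\sigma(0)\in C_0^\infty$ which is arbitrarily close to $\sigma(0)$ in $C^{\alpha,2}$ and bounded by a fixed constant in $C^{1+\alpha}\cap L^1$. Because $\na\sigma$ is bounded in $C^{\alpha,2}$ on $[0,t_*]$, the Eulerian equation for the difference shows that $d=\|\tilde\sigma-\sigma\|_{C^{\alpha,2}}$ obeys
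\[
d(t)\le C_*d(0)+C_*\int_0^t(d+\Gamma^{-1})\,dt'
\]
for $t\le t_*$, as long as $d\le1$, with $C_*$ depending only on $\sigma$ and $t_*$. If $d(0)$ and $\Gamma^{-1}$ are small, then $d<1$ on $[0,t_*]$. The solution $\tilde\sigma$ stays smooth while it is bounded (\cite{kmt}), and $\|\tilde\sigma(t_*)\|_{L^\infty}\ge N$.

\begin{thebibliography}{99}
\bibitem{al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. PDE {\bf 14} (1989), 173-230.

\bibitem{bc} J. Bang, A. Cheskidov, Sharp finite-time blow-up for unforced axisymmetric Euler without swirl via multiscale data, arXiv:2611.18151 (2026).

\bibitem{c} P. Constantin, Lagrangian-Eulerian methods for uniqueness in hydrodynamic systems, Adv. Math. {\bf 278} (2015), 67-102.

\bibitem{csun} P. Constantin, W. Sun, Remarks on Oldroyd-B and related complex fluid models, Commun. Math. Sci. {\bf 10} (2012), 33-73.

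\bibitem{cmz} D. C\'ordoba, L. Mart\'{\i}nez-Zoroa, F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\Rr^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, arXiv:2308.12197 (2023).

\bibitem{e} T. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\Rr^3$, Ann. of Math. {\bf 194} (2021), 647-727.

\bibitem{g} G. P. Galdi, {\em An Introduction to the Mathematical Theory of the Navier-Stokes Equations}, second edition, Springer, New York, 2011.

\bibitem{ks} A. Kiselev, V. \v{S}ver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation, Ann. of Math. {\bf 180} (2014), 1205-1220.

\bibitem{kmt} R. Kupferman, C. Mangoubi, E. S. Titi, A Beale-Kato-Majda breakdown criterion for an Oldroyd-B fluid in the creeping flow regime, Commun. Math. Sci. {\bf 6} (2008), 235-256.

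\bibitem{swzz} F. Shao, D. Wei, P. Zhang, Z. Zhang, Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity, arXiv:2605.19716 (2026).

\bibitem{sh} S. Shkoller, Incompressible Euler blowup below the $C^{1,\fr13}$ threshold, arXiv:2603.10945 (2026).

\bibitem{ts} B. Thomases, M. Shelley, Emergence of singular structures in Oldroyd-B fluids, Phys. Fluids {\bf 19} (2007), 103103.

\bibitem{zgh} L. Zhao, B. Guo, H. Huang, Blow up solutions to a viscoelastic fluid system and a coupled Navier-Stokes/phase-field system in $\Rr^2$, arXiv:1101.2817 (2011).
\end{thebibliography}
\end{document}
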